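# Exact 1/t asymptotics of correlations for the infinite-horizon Lorentz gas and the Bunimovich stadium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the leading term of the correlation function of arbitrary Hölder observables for the planar infinite-horizon Lorentz flow, the stadium flow and the stadium map. It is an explicit sum of periodic functions divided by $t$, and the error is $O(t^{-1-\varepsilon})$. In particular, we prove the $1/t$ law for the velocity autocorrelation predicted by Friedman and Martin. We also prove Dettmann's correlation conjecture for planar tables with disjoint scatterers. The main tool is a general asymptotic formula for flows over two-sided Young towers which needs no smoothness in the flow direction.

## 1. Results

Let $Q$ be one of the following billiard tables.

* **Lorentz gas.** Remove from $\mathbb R^2/\mathbb Z^2$ finitely many convex scatterers with disjoint closures and $C^3$ boundaries of positive curvature. We assume there is a *corridor*, that is, a maximal open strip in $\mathbb R^2$ missing all lifted scatterers.
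* **Stadium.** Attach two half-discs of radius 1 to the ends of $[0,L]\times[-1,1]$, where $L>0$.

The unit-speed billiard flow $\Phi_t$ preserves normalised volume $\mu$ on $Q\times S^1$. For mean-zero $v,w$ put
$$\rho_{v,w}(t)=\int v\cdot w\circ\Phi_t\,d\mu .$$
"Hölder" means Hölder on $Q\times S^1$, with no matching condition at collisions. Thus the velocity $V$ is Hölder.

### Previous results

Both systems satisfy central limit theorems with normalisation $\sqrt{t\log t}$, and their functional versions [BG, SV, CD, LMM]. The expected cause is a $1/t$ tail in the correlations. For the Lorentz gas this was predicted by Friedman and Martin [FM]. Dettmann [De, Conjecture 3] conjectured that collision-free trajectories give the whole leading term, for all Hölder observables. His two geometric conjectures were proved in [NSV], where this dynamical one was left open.

The best rigorous results I know of are the following.

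* Bálint, Butterley and Melbourne [BBM] proved the upper bound $O(1/t)$ when one observable has sufficiently many derivatives along the flow. This excludes the velocity. They pose even the upper bound for Hölder observables as an open problem [BBM, Remark 1.1(b)].
* The limit theorems imply that typically $t\rho_{v,v}(t)\not\to0$ [BG, BBM].
* For the stadium *map*, the upper bound $O(1/n)$ is due to Chernov and Zhang [CZ2]. Bruin, Melbourne and Terhesiu [BMT] give asymptotics for observables of nonzero mean supported in the inducing set.
* Melbourne and Terhesiu [MT] obtained sharp lower bounds for a class of noninvertible semiflows.

### New results

A *channel* $\mathcal C$ is a family of parallel neutral periodic orbits, as follows.

* In the Lorentz gas, each corridor modulo $\mathbb Z^2$ gives two channels, one for each direction $e_{\mathcal C}$ along it. There are finitely many.
* In the stadium there is one channel, formed by the vertical orbits.

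A channel has a period $\ell_{\mathcal C}$ and a width $d_{\mathcal C}$. For the stadium these are $4$ and $L$. Its phase points have coordinates $(z,x)\in(\mathbb R/\ell_{\mathcal C}\mathbb Z)\times(0,d_{\mathcal C})$, in which the flow is $z\mapsto z+t$. Put
$$v_{\mathcal C}(z)=\int_0^{d_{\mathcal C}}v(z,x)\,dx,\qquad
\kappa=\begin{cases}1&\text{(Lorentz gas)},\\[2pt] \dfrac{4+3\log3}{4-3\log 3}&\text{(stadium)}.\end{cases}$$

**Theorem 1.** *For both tables and all mean-zero Hölder $v,w$, there is $\varepsilon>0$ such that*
$$\rho_{v,w}(t)=\frac{\kappa}{2\pi|Q|\,t}\sum_{\mathcal C}\int_0^{\ell_{\mathcal C}}v_{\mathcal C}(z)\,w_{\mathcal C}(z+t)\,dz+O(t^{-1-\varepsilon}).$$
*In the Lorentz gas, the trajectories having a collision in $[0,t]$ contribute $O(t^{-1-\varepsilon})$ to $\rho_{v,w}(t)$.*

The last assertion is Dettmann's conjecture for these tables, with a power saving.

**Corollary 2.** *For the Lorentz gas let $\Sigma=(2\pi|Q|)^{-1}\sum_{\mathcal C}\ell_{\mathcal C}d_{\mathcal C}^2\,e_{\mathcal C}\otimes e_{\mathcal C}$, and let $\Delta_t=\int_0^tV\circ\Phi_s\,ds$ be the displacement. There are $\varepsilon>0$ and a matrix $\Sigma_1$ such that*
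$$\int V\otimes V\circ\Phi_t\,d\mu=\frac{\Sigma}{t}+O(t^{-1-\varepsilon}),\qquad
\int\Delta_t\otimes\Delta_t\,d\mu=2\Sigma\,t\log t+\Sigma_1t+O(t^{1-\varepsilon}).$$

For example, with one disc of radius $r\in(8^{-1/2},1/2)$,
$$\int V\cdot V\circ\Phi_t\,d\mu\sim\frac{2(1-2r)^2}{\pi(1-\pi r^2)\,t}.$$
The Gaussian limit of $\Delta_t/\sqrt{t\log t}$ has covariance $\Sigma$, so the second moment is twice what the limit law suggests. Dettmann [De] derived this doubling from his conjectures. He also reports an unpublished proof of it by Bálint, Chernov and Dolgopyat.

Let $f:X\to X$ be the collision map. We use arclength $r$ and the angle $\psi$ to the normal as coordinates. The invariant probability is $d\nu=\cos\psi\,dr\,d\psi/(2|\partial Q|)$.

**Theorem 3.** *For the stadium, let $v,w:X\to\mathbb R$ be Hölder with mean zero. For $i\in\mathbb Z/2\mathbb Z$ let $v_i,w_i$ be the integrals of $v(r,0)$, $w(r,0)$ over the $i$-th flat side. Then, for some $\varepsilon>0$,*
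$$\int v\cdot w\circ f^n\,d\nu=\frac{\kappa}{8(\pi+L)\,n}\sum_{i}v_i\,w_{i+n}+O(n^{-1-\varepsilon}).$$

Section 2 proves that the correlations of a flow over a Young tower come from orbits that do not return to the base. Section 3 verifies the hypotheses for billiards. Sections 4 and 5 compute the contribution of these orbits.

Besides standard billiard geometry, we quote three dynamical results, each stated where it is used: the existence of Young towers, a lemma of Szász and Varjú, and the growth lemma for the stadium.

Throughout, $\langle s\rangle=1+|s|$ and $\hat g(b)=\int e^{ibs}g(s)\,ds$. Positive constants $c,C$ may change from line to line.

## 2. A general asymptotic formula

### 2.1 Statement

Let $\mathcal A$ be countable, and let $\sigma$ be the shift on $\Omega=\mathcal A^{\mathbb Z}$. Write $\omega=(\alpha,x)\in\Omega^-\times\Omega^+$, where $x=(\omega_j)_{j\ge0}$. Write $\omega\sim_k\omega'$ if the two sequences agree on $[-k,k]$.

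Let $\mathbb P$ be an invariant probability, with expectation $\mathbb E$ and marginals $\mathbb P^\pm$. Assume that the one-sided shift $(\Omega^+,\mathbb P^+)$ is a full-branch Gibbs–Markov map. Its transfer operator has the form
$$\mathcal L^nu(x)=\sum_{|\mathbf a|=n}g_n(\mathbf ax)u(\mathbf ax),\qquad \mathcal L1=1.$$
Let $\mathcal B$ be the space of Lipschitz functions for the metric $\theta^{\min\{j:x_j\ne x_j'\}}$, with norm $|u|_\infty+|u|_\theta$. We use these standard properties [AD], where $\gamma_0<1$:
$$\|g_n(\mathbf a\,\cdot)\|_{\mathcal B}\le C\,\mathbb P[\mathbf a],\qquad
\Big\|\mathcal L^nu-\int u\,d\mathbb P^+\Big\|_{\mathcal B}\le C\gamma_0^n\|u\|_{\mathcal B},\qquad
C^{-1}\le\frac{d\mathbb P}{d(\mathbb P^-\otimes\mathbb P^+)}\le C. \tag{1}$$
They persist when $\theta\in(0,1)$ is increased.

Let $S_t$ be the suspension flow with roof $\varphi:\Omega\to(0,\infty)$. Its invariant probability is $\bar{\mathbb P}=(\mathbb P\times du)/\bar\varphi$, where $\bar\varphi=\mathbb E\varphi$. We write $\varphi_n$ for Birkhoff sums. For an observable $v$, put $v^\omega(u)=v(\omega,u)$ if $0\le u<\varphi(\omega)$, and $v^\omega(u)=0$ otherwise.

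For a function $G$ on $\Omega$ put
$$\square G=G(\alpha,x)-G(\alpha',x)+G(\alpha',x')-G(\alpha,x').$$
We regard this as a random variable under $\mathbb Q=(\mathbb P^-\otimes\mathbb P^+)^{\otimes2}$. Our hypotheses are:

* **(A1)** $\inf\varphi>0$, and $|\varphi(\omega)-\varphi(\omega')|\le C\theta^k$ when $\omega\sim_k\omega'$, $k\geq0$. For some $p>1$, $\mathbb P(\varphi>t)=O(t^{-p})$.
* **(A2)** The temporal distance $D=\sum_{j\in\mathbb Z}\square(\varphi\circ\sigma^j)$ has an absolutely continuous law.
* **(A3)** $v$ is bounded with mean zero. There are $\eta\in(0,1]$ and $K_v\in L^1(\mathbb P)$ such that, for $\omega\sim_k\omega'$ and $\delta\in\mathbb R$,
$$\|v^\omega(\cdot+\delta)-v^{\omega'}\|_{L^1(\mathbb R)}\le K_v(\omega)(\theta^k+|\delta|)^\eta .$$
The same holds for $w$.

Let $E_t=\{(\omega,u):u+t<\varphi(\omega)\}$ be the set of points with no return to the base by time $t$.

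**Theorem 4.** *Under (A1)–(A3), with $q=\min(p,2p-2)$,*
$$\int v\cdot w\circ S_t\,d\bar{\mathbb P}=\int_{E_t}v\cdot w\circ S_t\,d\bar{\mathbb P}+O\big(t^{-q}(\log t)^C\big).$$

The natural size of the first term is $t^{-(p-1)}$, and $q>p-1$.

We split according to the number of returns. Orbits with at most about $\log^3t$ returns are estimated directly. For the others, a Dolgopyat-type estimate removes all frequencies from a fixed $b_0>0$ up to any power of $t$. This is why no smoothness along the flow is needed. Low frequencies are treated by operator renewal theory, in the spirit of [Sa, Go, MT].

### 2.2 Few returns

Put $\ell(a)=C_0+\sup_{\omega_0=a}\varphi$, with $C_0$ large. By (A1), $\mathbb P(\ell(\omega_0)>s)\le Cs^{-p}$.

**Lemma 5.** *The points with at least one and fewer than $N$ returns by time $t$ have measure $O(N^{p+2}t^{-p})$.*

*Proof.* Fix $1\le n<N$. The values of $u$ giving exactly $n$ returns form an interval of length at most $\min(\varphi,\varphi\circ\sigma^n)$. It is empty unless $\varphi_{n+1}>t$, in which case $\ell(\omega_j)>t/N$ for some $0\le j\le n$. Choose $i\in\{0,n\}\setminus\{j\}$. By (1),
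$$\mathbb E\big[\ell(\omega_i)1_{\{\ell(\omega_j)>t/N\}}\big]\le C(N/t)^p .$$
Sum over $j$ and $n$. ∎

### 2.3 Reduction to the one-sided shift

We use Sinai's coboundary construction. Let $\omega^*$ be $\omega$ with its past replaced by a fixed past. Put
$$\chi(\omega)=\sum_{j\ge0}\big(\varphi(\sigma^j\omega)-\varphi(\sigma^j\omega^*)\big),\qquad \zeta=\varphi-\chi+\chi\circ\sigma .$$
Then $\chi$ is bounded and $\zeta$ depends only on $x$. Splitting the sum at $k/2$ gives $|\chi(\omega)-\chi(\omega')|\le C\theta^{k/2}$ for $\omega\sim_k\omega'$. Replace $\theta$ by $\theta^{1/2}$. Then $\zeta$ is uniformly Lipschitz on 1-cylinders. By telescoping,
$$D=\sum_{j<0}\square(\zeta\circ\sigma^j), \tag{2}$$
and the $j$-th term is $O(\theta^{|j|})$.

Put $\tilde v^\omega(u)=v^\omega(u+\chi(\omega))$, and define $\tilde w$ likewise. These functions still satisfy the estimate in (A3). The orbits with exactly $n$ returns contribute $J_n(t)/\bar\varphi$ to the correlation, where
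$$J_n(s)=\mathbb E\int\tilde v^\omega(u)\,\tilde w^{\sigma^n\omega}(u+s-\zeta_n)\,du .$$

Fix a large $t$, and set
$$k=\lceil\log^3t\rceil,\qquad N=3k+1,\qquad\delta=t^{-p/\eta}.$$
Define $v_*^\omega$ by taking the conditional expectation of $\tilde v^\omega$ given $\omega_{-k},\dots,\omega_k$, and then convolving in $u$ with a smooth compactly supported mollifier of scale $\delta$. Define $w_*$ likewise. These functions are uniformly bounded and supported in $[-C,\varphi(\omega)+C]$. Moreover
$$\mathbb E\int v_*^\omega\,du=0,\qquad \mathbb E\|\tilde v^\omega-v_*^\omega\|_{L^1}=O(t^{-p}),$$
and the same holds for $w_*$. We take $C_0$ so large that $|\zeta|\le\ell(\omega_0)$ and the supports lie in $[-\ell(\omega_0),\ell(\omega_0)]$.

Define $J_n^*$ like $J_n$, using $v_*,w_*$, and put $Z=\sum_{n\ge N}J_n^*$. Since $\inf\varphi>0$, the intervals $[\varphi_n-C,\varphi_{n+1}+C]$, $n\in\mathbb Z$, have bounded overlap. Hence the sum over $n$ is controlled by the $L^1$ norm of either observable times the supremum of the other. This gives $\sum_n|J_n^*|\le C$ and $\sum_n|J_n-J_n^*|=O(t^{-p})$. By Lemma 5, it remains to prove
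$$Z(t)=O\big(t^{-q}(\log t)^C\big). \tag{3}$$
Note that $J_n^*(s)=0$ for $s<(n-1)\inf\varphi-C$. So $Z$ is bounded, continuous, and zero near $-\infty$.

Let $\mathcal L_bu=\mathcal L(e^{ib\zeta}u)$. We have
$$\hat J_n^*(b)=\mathbb E\big[\hat v_*^\omega(-b)\,e^{ib\zeta_n}\,\hat w_*^{\sigma^n\omega}(b)\big].$$
After composition with $\sigma^k$, the integrand depends only on $x$. So for $n\ge m\ge2k+1$,
$$\hat J_n^*(b)=\int B_b\,\mathcal L_b^{\,n-m}A_b^m\,d\mathbb P^+, \tag{4}$$
where
$$A_b^m=\mathcal L^m\big(e^{ib(\zeta_m-\zeta_k)}\hat v_*^{\sigma^k\omega}(-b)\big),\qquad B_b=e^{ib\zeta_k}\hat w_*^{\sigma^k\omega}(b).$$

### 2.4 High frequencies

The maps $x\mapsto\zeta_n(\mathbf ax)$, $|\mathbf a|=n$, are uniformly Lipschitz. With (1), this gives
$$|\mathcal L_b^nu|_\infty\le|u|_\infty,\qquad|\mathcal L_b^nu|_\theta\le C_1\langle b\rangle|u|_\infty+\theta^n|u|_\theta. \tag{5}$$
Following Dolgopyat [Do], put $\|u\|_b=\max\{|u|_\infty,\ |u|_\theta/(2C_1\langle b\rangle)\}$. Then $\|\mathcal L_b^n\|_b\le3/2$ for all $n$.

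**Lemma 6.** *For each $b_0>0$ there are $c,C>0$ such that $\|\mathcal L_b^n\|_b\le Ce^{-cn/\log(2+|b|)}$ for all $|b|\ge b_0$ and $n\geq 0$.*

*Proof.* By (A2) and the Riemann–Lebesgue lemma, there is $c_0>0$ with $\mathbb E_{\mathbb Q}|e^{ibD}-1|\ge c_0$ for $|b|\ge b_0$.

Take $n=\lceil K\log(2+|b|)\rceil$, with $K$ large, and let $\|u\|_b\le1$. Write $\int|\mathcal L_b^nu|\,d\mathbb P^+=1-\epsilon$. Choose $g(x)$ of modulus one with $g\,\mathcal L_b^nu=|\mathcal L_b^nu|$, and put
$$\Gamma(\omega)=g(x)\,(e^{ib\zeta_n}u)(\sigma^{-n}\omega).$$
Then $|\Gamma|\le1$ and $\mathbb E\Gamma=1-\epsilon$, so $\mathbb E|\Gamma-1|^2\le2\epsilon$. By (1), the product
$$\Xi=\Gamma(\alpha,x)\,\overline{\Gamma(\alpha',x)}\,\Gamma(\alpha',x')\,\overline{\Gamma(\alpha,x')}$$
satisfies $\mathbb E_{\mathbb Q}|\Xi-1|\le C\sqrt\epsilon$.

The factors $g$ cancel in $\Xi$. The values of $u$ at $\sigma^{-n}(\alpha,x)$ and $\sigma^{-n}(\alpha,x')$ differ by $O(\langle b\rangle\theta^n)$, and likewise for $\alpha'$. So (2) gives
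$$\Xi=\varrho\, e^{ibD}+O(\langle b\rangle\theta^n)\quad\text{with }0\le\varrho\le1 .$$
Since $|e^{ibD}-1|\le2|\varrho e^{ibD}-1|$, we obtain $c_0\le C\sqrt\epsilon+C\langle b\rangle\theta^n$. For large $K$ this forces $\epsilon\ge c_1>0$. Increasing $K$ again, (1) gives
$$|\mathcal L_b^{2n}u|\le\mathcal L^n|\mathcal L_b^nu|\le1-c_1+C\langle b\rangle\gamma_0^n\le1-c_1/2 .$$
With (5), we get $\|\mathcal L_b^{2n}\|_b\le\max(1-c_1/2,\,3/4)$. Now iterate. ∎

By (1), $\|A_b^{2k+1}\|_b\le C$. Mollification gives $\|B_b\|_{L^1}\le C\langle\delta b\rangle^{-5}$. Hence (4) and Lemma 6 give, for $|b|\ge b_0$,
$$\sum_{n\ge N}|\hat J_n^*(b)|\le C\log(2+|b|)\,e^{-ck/\log(2+|b|)}\langle\delta b\rangle^{-5}.$$
So on $\mathbb R\setminus\{0\}$ the distribution $\hat Z$ is the function
$$\hat Z(b)=\int B_b\,(I-\mathcal L_b)^{-1}A_b\,d\mathbb P^+,\qquad A_b:=A_b^N. \tag{6}$$
For $|b|\le\delta^{-2}$ the exponential factor is at most $e^{-c\log^2t}$. The integral of the bound over $|b|>\delta^{-2}$ is $O(\delta)$. Therefore
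$$\int_{|b|\ge b_0}|\hat Z(b)|\,db=O(t^{-p}). \tag{7}$$

### 2.5 Low frequencies

Let $\mathcal W$ denote the continuous Banach-space-valued functions on $\mathbb R$ with
$$\|g\|_{\mathcal W}=\sup_s\langle s\rangle^p\|g(s)\|<\infty .$$
Since $p>1$, convolution is bounded on these spaces. Let $\widehat{\mathcal W}$ be the space of their Fourier transforms, with the same norm.

Write $\mathcal L_b=\mathcal L+ibG_b$, where $G_bu=\mathcal L\big(u\int_0^\zeta e^{ibr}dr\big)$.

**Lemma 7.** *Let $\beta\in C_c^\infty(\mathbb R)$. Then $\beta A$, $\beta B$ and $\beta G$ belong to $\widehat{\mathcal W}$, with values in $\mathcal B$, in $L^1$, and in the bounded operators on $\mathcal B$, respectively. The first two have norm $O(N^{p+1})$.*

*Proof.* Let $\check\beta$ be the inverse transform of $\beta$. The inverse transform of $\beta A$, evaluated at $s$ and $x$, is
$$\sum_{|\mathbf a|=N}g_N(\mathbf ax)\int\check\beta\big(s+u-(\zeta_N-\zeta_k)(\mathbf ax)\big)\,v_*^{\sigma^k\mathbf a}(u)\,du .$$
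Here $v_*^{\sigma^k\mathbf a}$ depends only on $a_0,\dots,a_{2k}$.

Put $S(\mathbf a)=\sum_{j<N}\ell(a_j)$. As a function of $x$, the integral has $\mathcal B$-norm $O(1)$. If $|s|\ge4S(\mathbf a)$, the argument of $\check\beta$ has modulus at least $|s|/2$, so the norm is $O(\langle s\rangle^{-p})$. By (1), the sum has norm at most
$$C\,\mathbb P(4S>|s|)+C\langle s\rangle^{-p}\le CN^{p+1}\langle s\rangle^{-p}.$$
Continuity in $s$ follows by dominated convergence.

For $\beta B$, apply the same estimate to $\int\check\beta(s-u-\zeta_k)w_*^{\sigma^k\omega}(u)\,du$. For $\beta G$, apply it with words of length one to $\int_0^{\zeta(ax)}\check\beta(s-r)\,dr$. ∎

Let $Pu=\int u\,d\mathbb P^+$ and $P^\perp=I-P$. Put $U_b=I-\mathcal L-G_b(ibP^\perp+P)$. Then
$$I-\mathcal L_b=U_b\,(P^\perp+ibP). \tag{8}$$
We have $PU_0=-\bar\varphi P$, and $U_0=I-\mathcal L$ on $\ker P$. So $U_0$ is invertible and $PU_0^{-1}=-P/\bar\varphi$.

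**Lemma 8.** *If $\beta\in C_c^\infty$ is supported close enough to $0$, then $\beta U^{-1}\in\widehat{\mathcal W}$.*

*Proof.* This is Wiener's localisation argument. Fix $\beta_0\in C_c^\infty(-2,2)$ equal to 1 on $[-1,1]$. By Lemma 7, $\beta_0(I-U_0^{-1}U_b)=\hat g$ with $g\in\mathcal W$ and $\int g=0$. Define $g_\epsilon\in\mathcal W$ by $\hat g_\epsilon(b)=\beta_0(b/\epsilon)\hat g(b)$. Since $\int g=0$,
$$\|g_\epsilon\|_{L^1}\le C\int\|g(r)\|\min(1,\epsilon|r|)\,dr .$$
Fix $\epsilon\le1$ for which this is at most $1/2$.

If $n$ numbers sum to $s$, one has modulus at least $|s|/n$. Hence $\|g_\epsilon^{*n}\|_{\mathcal W}\le n^{p+1}2^{1-n}\|g_\epsilon\|_{\mathcal W}$. For $\beta$ supported in $[-\epsilon,\epsilon]$, the series $\beta U^{-1}=\sum_{n\ge0}\beta\,\hat g_\epsilon^{\,n}U_0^{-1}$ therefore converges in $\widehat{\mathcal W}$. ∎

*Proof of Theorem 4.* Fix $\beta$ as in Lemma 8, equal to 1 on some interval $[-b_0,b_0]$. This choice does not depend on $t$. By (6) and (8), for $b\ne0$,
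$$\hat Z=(1-\beta^3)\hat Z+\hat f_0+\frac{\hat f_1\hat f_2}{ib}, \tag{9}$$
where
$$\hat f_0=\beta^3\!\int B_bP^\perp U_b^{-1}A_b\,d\mathbb P^+,\qquad\hat f_1=\beta\!\int B_b\,d\mathbb P^+,\qquad\hat f_2=\beta^2\!\int U_b^{-1}A_b\,d\mathbb P^+ .$$
Lemmas 7 and 8 give $\|f_0\|_{\mathcal W}+\|f_1\|_{\mathcal W}\|f_2\|_{\mathcal W}\le CN^{2p+2}$. Since both observables have mean zero,
$$\hat f_1(0)=\int B_0\,d\mathbb P^+=0,\qquad\hat f_2(0)=-\bar\varphi^{-1}\int A_0\,d\mathbb P^+=0 .$$
So for $i=1,2$ the function $F_i(s)=\int_s^\infty f_i$ satisfies $|F_i(s)|\le C\|f_i\|_{\mathcal W}\langle s\rangle^{1-p}$ on all of $\mathbb R$. Away from $0$, the last term of (9) is the transform of $F_1*f_2$, a function vanishing at $\pm\infty$. Integrating by parts on $(-\infty,t/2)$ gives
$$F_1*f_2(t)=\int_{t/2}^\infty F_1(t-r)f_2(r)\,dr+\int_{t/2}^\infty f_1(r)F_2(t-r)\,dr-F_1(t/2)F_2(t/2).$$
Each term is at most
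$$CN^{2p+2}\Big(t^{-p}\int_0^t\langle r\rangle^{1-p}dr+t^{2-2p}\Big)\le CN^{2p+2}t^{-q}\log t .$$

Let $f_3$ be the inverse transform of $(1-\beta^3)\hat Z$. By (7), it is $O(t^{-p})$ and vanishes at $\pm\infty$.

The bounded continuous function $Z-f_0-F_1*f_2-f_3$ has Fourier transform supported in $\{0\}$, so it is constant. It tends to zero at $-\infty$, so it is zero. This proves (3). ∎

### 2.6 Discrete time

*Theorem 4 also holds for the discrete-time tower, without (A2), if $\varphi$ is an integer-valued function of $\omega_0$ and the differences of its values have greatest common divisor 1.* In (A3) one uses $\ell^1(\mathbb Z)$ and $\delta=0$.

Indeed, now $\chi=0$ and no mollifier is needed. Replace time integrals by sums, take $b\in[-\pi,\pi]$, and replace the factor $ib$ by $e^{ib}-1$ in §2.5. The only step that changes is Lemma 6.

By (5), $\mathcal L_b$ has spectral radius at most 1 and essential spectral radius less than 1. An eigenfunction with eigenvalue $\lambda$ of modulus one satisfies $u(ax)=\lambda e^{-ib\varphi(a)}u(x)$; see [AD]. Iterating this identity shows that the Lipschitz function $u$ is constant. Then $e^{ib\varphi}$ is constant, so $b=0$. By continuity in $b$, we get $\|\mathcal L_b^n\|\le Ce^{-cn}$ for $b_0\le|b|\le\pi$, which replaces Lemma 6.

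## 3. The billiards satisfy the hypotheses

For the Lorentz gas let $Y=X$. For the stadium let $Y$ consist of the collisions with an arc whose preceding collision is not with that arc. Let $T:Y\to Y$ be the first return map, $\nu_Y$ the normalised restriction of $\nu$, and $H$ the flow time from $y$ to $Ty$. In both cases
$$\inf H>0,\qquad\nu_Y(H>t)=O(t^{-2}).$$

The map $T$ has a Young tower [Yo] with exponential tails. This is due to Chernov [Ch] for the Lorentz gas, and to Markarian [Ma] for the stadium; see also [CZ1, BG]. We use the following properties, discarding null sets.

* **(T1)** There are a family of disjoint stable manifolds and a family of disjoint unstable manifolds, called *leaves*, which cross a curvilinear rectangle in $Y$ from side to side. Each stable leaf meets each unstable leaf once. The set $\Lambda$ of intersection points is partitioned into $s$-subsets $\Lambda_a$, $a\in\mathcal A$. On $\Lambda_a$, the map $F=T^{\tau(a)}$ respects leaves and has a $u$-subset of $\Lambda$ as its image.
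* **(T2)** The points of a stable leaf $\gamma$ hit the same sequence of boundary components in the future, and $|T^j\gamma|\le C\theta^j$. The same holds for unstable leaves in the past.
* **(T3)** Coding by $F$-itineraries gives a map $\pi:\Omega\to\Lambda$, under which $x$ determines the stable leaf and $\alpha$ the unstable leaf. There is a measure $\mathbb P$ as in §2.1 such that $\tau$ has exponential tails and
$$\nu_Y=(\mathbb E\tau)^{-1}\sum_{j\ge0}T^j_*\pi_*(\mathbb P|_{\{\tau>j\}}).$$

Put $\varphi=\sum_{j<\tau}H\circ T^j\circ\pi$. Then $\Pi(\omega,u)=\Phi_u(\pi\omega)$ is a measure-preserving semiconjugacy from $S_t$ to $\Phi_t$. Let $\mathsf n(\omega_0)$ be the number of iterates of $f$ that make up $F$.

**Lemma 9.** *(A1) holds for every $p<2$, and (A2) holds. The lifts of mean-zero Hölder observables satisfy (A3), for both the flow and the map.*

*Proof.* Let $\Theta=\sin\psi\,dr$, with $\sin\psi$ the tangential component of the velocity. Suppose $f^j$ is smooth on a curve $\gamma$ from $y$ to $y'$. The first variation formula for length shows that the time $t_j$ of the $j$-th collision satisfies
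$$t_j(y')-t_j(y)=\int_{f^j\gamma}\Theta-\int_\gamma\Theta. \tag{10}$$

**(A1).** We have $H\in L^p$ for all $p<2$, and $\tau$ has all moments. Hölder's inequality gives $\varphi\in L^p$ for all $p<2$.

Let $\omega=(\alpha,x)\sim_k\omega'=(\alpha',x')$. Join $\pi\omega$ to $\pi(\alpha',x)$ by a stable arc, and that point to $\pi\omega'$ by an unstable arc. The first arc is the $F^k$-image of a stable arc. The second is the $F^{k+1}$-preimage of an unstable arc. By (T2), both satisfy
$$|T^j\gamma|\le C\theta^k\qquad(0\le j\le\tau). \tag{11}$$
Now (10) gives $|\varphi(\omega)-\varphi(\omega')|\le C\theta^k$.

**(A2).** In the sum defining $D$, pair the terms with $j\ge0$ along stable arcs and those with $j<0$ along unstable arcs. By (10) and (T2), the sum telescopes to the integral of $\Theta$ around the quadrilateral bounded by the four leaves. By Stokes' theorem, $|D|$ is the area of this quadrilateral for the form $\cos\psi\,dr\,d\psi$. This identity is classical; see [CM, Chapter 6].

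Each family of leaves is linearly ordered. By (T3), $\pi_*\mathbb P\le C\nu$, so single leaves have measure zero. Let $\mathsf u(x)$ be the $\mathbb P^+$-measure of the stable leaves to the left of the leaf of $x$. Then $\mathsf u$ is uniformly distributed on $[0,1]$.

For almost every $(\alpha,\alpha')$, the unstable leaves between them have $\mathbb P^-$-measure $m>0$. Fix such a pair, fix $x'$, and regard $D$ as a function of $x$. Then $|D(x_1)-D(x_2)|$ is the area of the quadrilateral given by $\alpha,\alpha',x_1,x_2$. Using $\pi_*\mathbb P\le C\nu$ and (1),
$$|D(x_1)-D(x_2)|\ge c\,m\,|\mathsf u(x_1)-\mathsf u(x_2)| .$$
Hence $\mathbb P^+(D\in I)\le|I|/(cm)$ for every interval $I$. Fubini's theorem gives (A2).

**(A3).** Put $c_j(\omega)=1$ if the $j$-th collision of $\pi\omega$ is on a curved component. Put $c_j(\omega)=1/\cos\psi(f^j\pi\omega)$ if it is on a flat side. We claim that, for $\omega\sim_k\omega'$ and $0\le j\le\mathsf n$, the $j$-th collisions of the two orbits differ by at most $Cc_j\theta^k$ in position, angle and time.

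For the Lorentz gas this is (10) and (11).

In the stadium, an orbit from $y$ to $Ty$ first makes equally spaced collisions with one arc, at a constant angle $\psi$. After unfolding the flat reflections, it then follows a single segment of length at least $L$. The direction of this segment is an affine function of the coordinates of $Ty$. That direction and $\psi$ determine, affinely, the position of the last collision on the first arc. So along a curve with constant itinerary, all these arc collisions are affine functions of $(y,Ty)$ with bounded coefficients. For them the claim follows from (10) and (11).

The flat collisions are the intersections of the unfolded segment with horizontal lines. Moving its endpoints by $O(\theta^k)$ changes its direction by $O(\theta^k)$ and moves these intersections by $O(\theta^k/\cos\psi)$. This proves the claim.

Now compare time $u+\delta$ on the first orbit with time $u$ on the second. Outside a set of $u$ of length $C\sum_j(|\delta|+c_j\theta^k)$, they lie in flights with the same index $j$. The phase points are then $O(|\delta|+(c_j+c_{j+1})\theta^k)$ apart. Flights in the stadium have bounded length. So for both tables, an $\eta$-Hölder observable satisfies (A3) with
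$$K_v=C\Big(\varphi+\sum_{j<\mathsf n}c_j\Big).$$
This is integrable because $1/\cos\psi\in L^1(\nu)$. The claim also gives (A3) for the map directly. ∎

Let $n_t$ be the number of visits of a flow orbit to $Y$ during $(0,t]$. Compare $E_t$ with $\Pi^{-1}\{n_t\le K\log t\}$.

* A point in the first set but not the second has $\tau>K\log t$. Such points have $\bar{\mathbb P}$-measure $O(t^{-2})$ if $K$ is large.
* A point in the second set but not the first has between 1 and $K\log t$ returns, so Lemma 5 applies.

Fix such a $K$. Theorem 4, with $p$ close to 2, gives
$$\rho_{v,w}(t)=\int_{\{n_t\le K\log t\}}v\cdot w\circ\Phi_t\,d\mu+O(t^{-3/2}). \tag{12}$$

For each table we will verify the following estimate. There are $\gamma\in[0,1)$ and $a\in(0,1]$ such that, for every $K'$,
$$\nu_Y(H\ge l,\ H\circ T^j\ge l)\le C_{K'}\,l^{-2}(\gamma^j+l^{-a})\qquad(1\le j\le K'\log l). \tag{13}$$

**Lemma 10.** *If (13) holds, then $\mu(n_t=n)\le Cn^3t^{-1}(\gamma^{n/4}+t^{-a/3})$ for $1\le n\le K\log t$.*

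*Proof.* Write $H^{(j)}=H\circ T^j$ and $m=t/(n+1)$. As in Lemma 5,
$$\mu(n_t=n)\le C\int\min(H^{(0)},H^{(n)})\,1_{\{\max_{0\le j\le n}H^{(j)}\ge m\}}\,d\nu_Y .$$
Consider the part of the integral where the maximum is attained at $j$. Choose $i\in\{0,n\}$ with $|i-j|\ge n/2$. This part is at most
$$\int_0^\infty\nu_Y\big(H^{(i)}\ge l,\ H^{(j)}\ge\max(l,m)\big)\,dl .$$
Put $\epsilon=\gamma^{n/4}+m^{-a/3}$. For $l\le\epsilon m$, bound the integrand by $Cm^{-2}$. For $l>\epsilon m\geq m^{2/3}$, use (13) and invariance. The result is at most
$$\frac Cm\big(\epsilon+\epsilon^{-1}\gamma^{n/2}+\epsilon^{-2}m^{-a}\big)\le\frac{C\epsilon}m .$$
Sum over $j$. ∎

## 4. The Lorentz gas

We use [SV, Lemma 16]; see also [CZ2, Lemma 5.1]. There is $a>0$ such that, for every $K'$,
$$\nu\big(m\le H<m+1,\ H\circ T^j>m^{1-a}\text{ for some }1\le j\le K'\log m\big)=O(m^{-3-a}).$$
Sum this over $l-1\le m\le l^{1+a}$, and add $\nu(H>l^{1+a})=O(l^{-2-2a})$. This gives (13) with $\gamma=0$. By (12) and Lemma 10,
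$$\rho_{v,w}(t)=\int_{\{n_t=0\}}v\cdot w\circ\Phi_t\,d\mu+O(t^{-1-\varepsilon}).$$
This is the last assertion of Theorem 1.

A sufficiently long free segment lies in a corridor, except for end pieces of bounded length [Bl]. A free segment of length $t$ therefore makes an angle $\vartheta=O(1/t)$ with some channel, and its endpoints lie within $O(1/t)$ of the corridor. Those with an endpoint outside the corridor have measure $O(t^{-2})$. Conversely, every segment with both endpoints in the corridor is free.

In channel coordinates, $d\mu=dz\,dx\,d\vartheta/(2\pi|Q|)$. The final position is
$$z'=z+t\cos\vartheta=z+t+O(1/t),\qquad x'=x+t\sin\vartheta .$$
Substitute $x'$ for $\vartheta$, so that $d\vartheta=(1+O(t^{-2}))\,dx'/t$. For $\eta$-Hölder observables, the channel contributes
$$\frac1{2\pi|Q|\,t}\int_0^{\ell_{\mathcal C}}\!\!\int_0^{d_{\mathcal C}}\!\!\int_0^{d_{\mathcal C}}v(z,x)\,w(z+t,x')\,dx'\,dx\,dz+O(t^{-1-\eta}).$$
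This proves Theorem 1 for the Lorentz gas. ∎

*Proof of Corollary 2.* We have $V_{\mathcal C}=d_{\mathcal C}e_{\mathcal C}$, which gives the first formula. Call its left side $M(t)$, and take $\varepsilon<1$. Then
$$\int_0^u(M+M^{\mathsf T})(s)\,ds=2\Sigma\log u+\text{const}+O(u^{-\varepsilon})\quad\text{as }u\to\infty.$$
The second moment of $\Delta_t$ is the integral of the left side over $0\le u\le t$. ∎

## 5. The stadium

Here long excursions come in clusters, and every fixed value of $n_t$ contributes to the leading term. The multiplicative random walk that describes a cluster appears in [BG]. We also need to follow the position and the vertical phase. In this section $p$ denotes a slope.

### 5.1 Passage through an end

Describe a nearly vertical flight near the right end by $(\xi,p)$. Here $p$ is its horizontal displacement per unit of vertical distance. The flight heads towards one of the horizontal lines at height $\pm1$, and $L+\xi$ is the abscissa where its extension meets that line. The flight ends on the arc exactly when $\xi>0$.

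Reflection in the full circle is a smooth map of $(\xi,p)$ near the origin. It fixes the origin and has linear part
$$(\xi,p)\mapsto(2p-3\xi,\ p-2\xi).$$
A flight entering the half-disc has $p>0$ and $\xi=2ps$ with $0<s<1$. Up to $O(p^2)$, its first two images are
$$\big(2p(1-3s),\ p(1-4s)\big)\qquad\text{and}\qquad\big(2p(5s-2),\ p(8s-3)\big).$$
So the orbit leaves after one collision if $s>\frac13+Cp$, and after two if $s<\frac13-Cp$. In between, one of these two cases occurs. The outgoing slope has modulus $p'=p(\lambda(s)+O(p))$, where
$$\lambda(s)=\begin{cases}3-8s,&0\le s\le1/3,\\4s-1,&1/3\le s\le1.\end{cases}$$
The function $\lambda$ is Lipschitz, with values in $[\frac13,3]$, and
$$\varrho:=\int_0^1\frac{ds}{\lambda(s)}=\frac34\log3<1,\qquad\kappa=1+2\sum_{n\ge1}\varrho^n. \tag{14}$$

On each of the two branches, the outgoing coordinates are smooth functions of $(2ps,p)$ that vanish at the origin. Hence we can write
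$$p'=p\,\lambda(p,s),\qquad|\xi_{\rm out}|=2p'e(p,s),$$
where $\lambda(p,s)$ and $e(p,s)$ are smooth up to $p=0$, with bounded derivatives, and $\lambda(0,s)=\lambda(s)$. The subsequent flat collisions occur at distances $2p'(e+j)$, $j\geq0$, from the end. So the entry parameter at the opposite end is
$$s'=e(p,s)-\frac L{2p'}\pmod 1. \tag{15}$$
The left end is symmetric. Each passage contains exactly one visit to $Y$.

### 5.2 Proof of (13)

We use the growth lemma for the stadium return map [Ch, CZ1, CZ3], in the following weak form. There are $\gamma_1<1$ and $a\in(0,1]$ with this property. Let $W$ be a short unstable curve of bounded curvature, and cut $T^jW$ into components at the singularities. Then the proportion of $W$ mapped to components shorter than $\epsilon$ is at most
$$C\big((\gamma_1^j/|W|+1)\,\epsilon\big)^a .$$
We apply it only to curves $W$ and components near $\psi=0$, where the adapted and Euclidean lengths are comparable.

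If $H(y)\ge l$ with $l$ large, the orbit crosses the rectangle with slope $O(1/l)$. By §5.1 and time reversal, both $y$ and $Ty$ lie within $O(1/l)$ of the four points of $X$ where $r$ is an end of an arc and $\psi=0$.

Foliate these neighbourhoods in $Y$ by parallel unstable segments $W$. They have length $O(1/l)$, and the transverse parameter ranges over a set of length $O(1/l)$.

Suppose $y\in W$ and $H(T^jy)\ge l$. All points of the component of $T^{j+1}W$ through $T^{j+1}y$ have just made the same number of flat bounces. So this component lies in such a neighbourhood, and has length $O(1/l)$. By the growth lemma, these $y$ occupy a length of $W$ at most $Cl^{-1}(\gamma_1^{aj}+l^{-a})$. Integrating over $W$ proves (13).

### 5.3 Orbits with exactly $n$ passages

**Lemma 11.** *Put $\kappa_0=1$ and $\kappa_n=2\varrho^n$ for $n\ge1$. For $\eta$-Hölder $v,w$ there are $c,C>0$ such that, for $0\le n\le c\log t$,*
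$$\int_{\{n_t=n\}}v\cdot w\circ\Phi_t\,d\mu=\frac{\kappa_n}{2\pi|Q|\,t}\int_0^4v_{\mathcal C}(z)w_{\mathcal C}(z+t)\,dz+O\big(C^nt^{-1-\eta/2}\big).$$

*Proof.* Write $\epsilon_n$ for quantities of the form $C^{n+1}/t$. They are small if $c$ is small and $t$ is large.

**Initial conditions.** If $n_t=n$, one of the excursions meeting $[0,t]$ has length at least $t/(n+1)$. Each passage changes a small slope by a factor between $1/4$ and $4$, in either direction of time. So the initial angle to the vertical is $u/t$ with $|u|\le C^{n+1}$, and the initial abscissa $x$ is within $O(\epsilon_n)$ of $[0,L]$.

Discarding a set of measure $O(\epsilon_n^2)$, we may assume $0<x<L$. Then $d\mu=dx\,dz\,du/(2\pi|Q|t)$. For every such $x$ and all $|u|\le C^{n+1}$, the slopes through the first $n+1$ passages are $O(\epsilon_n)$.

**Equidistribution.** Fix $z$ and $u\ne0$. Let $s_1(x),\dots,s_n(x)$ be the entry parameters of the first $n$ passages. We claim that, for Lipschitz $G$,
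$$\int_0^LG(x,s_1(x),\dots,s_n(x))\,dx=\int_0^L\!\!\int_{[0,1]^n}G(x,\mathbf s)\,d\mathbf s\,dx+O(\epsilon_n\|G\|_{\rm Lip}), \tag{16}$$
where the norm includes the supremum.

Put $m=1/p$. Call a $C^1$ graph $m=m(s)$ over $0<s<1$ *standard* if $|dm/ds|\le4/L$. Along a standard graph, on either branch, §5.1 and (15) give
$$\frac{dm'}{ds}=m\,\frac{d}{ds}\frac1{\lambda(s)}+O(1),\qquad\frac{ds'}{ds}=-\frac L2\,\frac{dm'}{ds}+O(1).$$
The derivative of $1/\lambda$ has modulus at least $4/9$. Hence $|dm'/ds'|=2/L+O(p)$.

So, after removing a set of length $O(p)$, the interval $(0,1)$ splits into intervals of length $O(p)$, each of which is mapped onto a standard graph. On each of them, $ds'/ds$ is constant up to a factor $1+O(p)$. On such an interval we may freeze $s$ in $G$ and replace the law of $s'$ by the uniform law. The total cost is $O(\epsilon_n\|G\|_{\rm Lip})$.

The same holds for the first step from $x$ to $s_1$. There $m$ is constant, and $s_1$ is affine in $x$ modulo 1, with derivative $\pm m/2$. Induction proves (16).

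**The final point.** Each flight between the top and the bottom has length $2+O(\epsilon_n^2)$, including those that hit an arc. So the vertical phase at time $t$ is $z+t+O(\epsilon_n)$. The function $w(z,x)$ may jump at the two collision phases, but this affects only a set of $z$ of length $O(\epsilon_n)$.

For $n=0$ the final abscissa is $x+u+O(1/t)$, and integration in $u$ gives the result.

Let $n\ge1$. Let $d_0$ be the distance from $x$ to the end the orbit is approaching. Put
$$r_j=\prod_{i\le j}\lambda(s_i)^{-1},\qquad y=\frac{|u|-d_0-L(r_1+\dots+r_{n-1})}{r_n}.$$
Each passage takes time $O(1)$. After $j$ passages the horizontal speed is $|u|(1+O(\epsilon_n))/(t\,r_j)$. Hence $n_t=n$ is equivalent to $0<y<L$, unless $y$ is within $O(\epsilon_n)$ of $0$ or $L$. When $n_t=n$, the final point is at distance $y+O(\epsilon_n)$ from the last end visited.

The function $y$ is Lipschitz in $(x,\mathbf s)$ with constant at most $C^{n+1}$, and $|\partial y/\partial u|\ge3^{-n}$. Smooth $v$ in $x$, and $w\,1_{(0,L)}$ in $y$, at scale $t^{-1/2}$. This places our integrand between two functions of $(x,\mathbf s)$ with Lipschitz norm $O(C^nt^{1/2})$, whose integrals over $(x,z,u,\mathbf s)$ differ by $O(C^nt^{-\eta/2})$. By (16), we may therefore treat $s_1,\dots,s_n$ as independent uniform variables, within the stated error.

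For each sign of $u$, substitute $y$ for $u$. Since $|du|=r_n\,dy$, the $u$-integral of the $w$ factor is $r_nw_{\mathcal C}(z+t)$. By (14), the $\mathbf s$-integral of $r_n$ is $\varrho^n$. The $x$-integral of $v$ is $v_{\mathcal C}(z)$. The two signs of $u$ give the factor 2. ∎

*Proof of Theorem 1 for the stadium.* In (12), use Lemma 11 for $n\le c'\log t$. Take $c'$ so small that the errors sum to $O(t^{-1-\eta/4})$. By Lemma 10, the terms with $c'\log t<n\le K\log t$ sum to $O(t^{-1-\varepsilon})$. Finally, $\sum_{n\le c'\log t}\kappa_n=\kappa+O(t^{-\varepsilon})$ by (14). ∎

### 5.4 Proof of Theorem 3

We first remove a possible period of the tower, as in [BMT]. Let $d$ be the greatest common divisor of the differences of the values of $\mathsf n$. Replace $F$ by $F^d$, which preserves (T1)–(T3). Now $d$ divides $\mathsf n$, and the differences of the values of $\mathsf n/d$ have greatest common divisor 1.

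The map $(\omega,j)\mapsto f^{dj}\pi\omega$ semiconjugates the tower of height $\mathsf n/d$ to $f^d$. The image measure is absolutely continuous and $f^d$-invariant. It equals $\nu$ because $f$ is mixing.

Apply §2.6 to $v$ and $w\circ f^i$, for $0\le i<d$. As in (12), the correlation at time $n$ equals, up to $O(n^{-3/2})$, the contribution of the orbits with at most $K\log n$ visits to $Y$.

Let $R$ be the number of collisions in an excursion from $Y$, and $R_{\rm sl}$ the number of them on the initial arc. Then $R\le H/2+R_{\rm sl}+C$. Also $\nu_Y(R_{\rm sl}>l)=O(l^{-3})$ [BG; LMM, §7]. So (13) holds for $R$, and Lemma 10 holds for the map.

Next discard the points whose first $n$ iterates meet an excursion with $R_{\rm sl}>l:=n/\log^2n$. Since $R$ has all moments of order less than 2, Hölder's inequality bounds their measure by
$$C\int R\,1_{\{R_{\rm sl}>l\}}\,d\nu_Y+Cnl^{-3}=O(n^{-4/3}).$$
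Each remaining orbit with $j\le c\log n$ visits meets an excursion with at least $n/(2j+2)$ flat bounces.

The proof of Lemma 11 now applies with $t=2n$. The phase $z$ is replaced by the side $i\in\mathbb Z/2\mathbb Z$. Every nearly vertical flight passes between the top and the bottom, so $i$ becomes $i+n$. On each side the measure is $dx\,du/(2|\partial Q|\cdot2n)$, and $|\partial Q|=2(\pi+L)$. Summing over $j$ as above gives
$$\frac{\kappa}{8(\pi+L)\,n}\sum_iv_iw_{i+n}+O(n^{-1-\varepsilon}).\qquad∎$$

As a check, take $v=w$ and $v_0=v_1=LI_v$. The coefficient of $1/n$ is then $\kappa L^2I_v^2/(4(\pi+L))$. This is the variance in the limit theorem of Bálint and Gouëzel, which the proof did not use.
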